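# Noncollapsed limits of G₂- and Spin(7)-manifolds are orbifolds outside codimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a noncollapsed Gromov–Hausdorff limit of manifolds with holonomy contained in $G_2$ or $\mathrm{Spin}(7)$ is a real-analytic orbifold outside a closed set of Hausdorff codimension at least six. The bound is sharp. This proves the Cheeger–Tian conjecture for the exceptional holonomy groups.

## Introduction

Joyce [J], Joyce–Karigiannis [JK] and Majewski [M] construct compact manifolds of exceptional holonomy by resolving orbifolds. Majewski singles out the converse as a central problem: to what extent is the boundary of the moduli space described by orbifolds?

Cheeger and Tian [CT] proposed an answer in 2005. They conjectured that noncollapsed limits of compact manifolds with special holonomy, with a certain characteristic number bounded, have only orbifold singularities outside codimension six. We prove this for $G_2$ and $\mathrm{Spin}(7)$, without compactness or a bound on a characteristic number.

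**Theorem.** *Let $X$ be a pointed Gromov–Hausdorff limit of complete $n$-manifolds $(M_k,p_k)$ with holonomy contained in $G_2$ ($n=7$) or $\mathrm{Spin}(7)$ ($n=8$), and with $\operatorname{vol}B(p_k,1)\ge v>0$. There is a closed set $Z\subset X$ with*
$$\dim_{\mathcal H}Z\le n-6$$
*such that every point of $X\setminus Z$ has a neighbourhood isometric to $O/\Gamma$. Here $\Gamma\subset \mathrm{SU}(2)$ is finite, possibly trivial, and $O\subset\mathbb R^{n-4}\times\mathbb C^2$ is an open set with a $\Gamma$-invariant, real-analytic, torsion-free $G_2$- or $\mathrm{Spin}(7)$-structure.*

Thus outside $Z$ the curvature is locally bounded, tangent cones are unique, and the singular set is a totally geodesic associative or Cayley submanifold. The whole singular set has dimension either $n-4$ or at most $n-6$.

The bound is attained. Nodal quintic threefolds are limits of smooth Calabi–Yau quintics [RZ, HS], and a node is not an orbifold point. Now take the product with $S^1$ or $T^2$.

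**Previous results.**

* The singular set has codimension at least four, by Cheeger–Tian [CT] for special holonomy and Cheeger–Naber [CN] for bounded Ricci curvature.
* It is rectifiable with locally finite measure, and at $\mathcal H^{n-4}$-almost every singular point the tangent cone is $\mathbb R^{n-4}\times\mathbb R^4/\Gamma$ (Jiang–Naber [JN]; see also [CJN]).
* For Kähler–Einstein Fano limits, Li–Tian [LT] proved orbifold regularity outside complex codimension three. This uses the algebraic structure of the limit [DS].
* For Einstein 5-manifolds, Huang–Ozuch [HO] proved orbifold regularity outside countably many points and nowhere dense subsets of Lipschitz curves. They pose orbifold regularity outside codimension five as an open problem.

To my knowledge, it was not known for $G_2$ or $\mathrm{Spin}(7)$ that the non-orbifold set is even $\mathcal H^{n-4}$-null. Tangent cones cannot decide the question, since isolated Calabi–Yau singularities can have tangent cone $\mathbb C\times\mathbb C^2/\mathbb Z_2$ (Hein–Naber; Székelyhidi [Sz]).

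**Method.** In [JK, M] a stratum is resolved using a harmonic form $\zeta$, and the bubbles have size $|\zeta|^{1/2}$. An arbitrary limit comes with no fibration and no $\zeta$. We show that the quadratic expressions $|\zeta|^2$ and $\langle\partial_i\zeta,\partial_j\zeta\rangle$ still make sense, as wedge products of differential forms, and that they satisfy the expected identities with small relative error (§4). Unique continuation then shows that the bubble size vanishes either identically or only in codimension two within the stratum (§§5–7).

The scheme of a centre manifold followed by a frequency function is Almgren's [A, DLS]. The model for the final step is Taubes's theorem on $\mathbb Z/2$-harmonic forms [T]. We also use Campanato iteration, refined Kato inequalities, the div–curl principle and Carleman weights. No result of [M] is used.

## 1. Preliminaries

Until the last paragraph of §7 we take $n=8$. A *limit space* is a space $X$ as in the theorem. We use the following known facts.

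**(P1)** [An, CC] Limit spaces are closed under rescaling and noncollapsed limits. We have $X=\mathcal R\sqcup\mathcal S$, where $\mathcal R$ is an open connected Ricci-flat manifold with a parallel Cayley form $\Phi$. Almost every pair of points is joined by a minimizing geodesic in $\mathcal R$. Convergence is smooth over the regular part of the limit, and volumes converge. The Bishop–Gromov inequality holds, with equality only for cones. Tangent cones are metric cones. The set $\mathcal S_2$ of points at which no tangent cone splits off $\mathbb R^3$ has dimension at most $2$.

**(P2)** [CN] Locally, $\mathcal S$ has Minkowski dimension at most $4$. So it can be cut off by functions whose gradients tend to zero in $L^2$. Stokes' theorem on $\mathcal R$ therefore holds for $L^2$ forms of bounded support whose differential is in $L^1$. This covers all our integrations by parts across $\mathcal S$.

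**(P3)** [CC, K] The Sobolev, Poincaré and mean value inequalities hold. If $\Delta f$ is bounded on a ball $B_\ell$, then
$$\sup_{B_{\ell/2}}|\nabla f|\lesssim \ell^{-4}\|\nabla f\|_{L^2(B_\ell)}+\ell\sup|\Delta f|.$$
By Bochner's formula, $\|\nabla^2f\|_{L^2(B_{\ell/2})}\lesssim\ell^{-1}\|\nabla f\|_{L^2(B_\ell)}+\|\Delta f\|_{L^2(B_\ell)}$.

**(P4)** [CC, G] A nonconstant function on $\mathcal R$ with $\nabla^2f=0$ splits a line off $X$. A function with $\nabla^2f=g$ makes $X$ a metric cone. The vertices of a cone form a Euclidean factor.

Write $\mathcal C_\Gamma=\mathbb R^4\times\mathbb C^2/\Gamma$, with coordinates $(y,z)$ and the standard Cayley form $\Phi_0$. Its *axis* is $\{z=0\}$.

**Lemma 1.** *A limit space that is a cone and splits off $\mathbb R^3$ is $\mathcal C_\Gamma$ for some finite $\Gamma\subset\mathrm{SU}(2)$.*

*Proof.* The triple cross product of the three parallel fields is a fourth parallel field. It is the gradient of its inner product with the radial field, so $X=\mathbb R^4\times C(Y)$. By (P2), $Y$ is a smooth Einstein 3-manifold, hence $Y=S^3/\Gamma$. The group $\Gamma\subset\mathrm{Spin}(7)$ fixes a Cayley plane pointwise, so it lies in $\mathrm{SU}(2)$. ∎

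## 2. Necks and charts

Fix $\Gamma\ne1$ and put $\mathcal C=\mathcal C_\Gamma$. Implicit constants may depend on $\Gamma$ and on an integer $N$ chosen in §3. We use a small parameter $\delta$, and $o(1)$ denotes a quantity tending to zero with $\delta$. The constants in §§2–3 are independent of $\delta$. Afterwards $\delta$ is fixed.

Define
$$\mathfrak r(x)=c_\Gamma\sup\big(\{0\}\cup\{\ell:\operatorname{vol}B(x,\ell)\ge\tfrac34\omega_8\ell^8\}\big),$$
with $c_\Gamma$ chosen so that $\mathfrak r=|z|$ on $\mathcal C$. Along any sequence converging to $\mathcal C$, volume convergence gives $\mathfrak r\to|z|$ locally uniformly.

Call $(x,\ell)$ *standard* if $(X,d/\ell,x)$ is $\delta$-close, in the pointed Gromov–Hausdorff sense, to $\mathcal C$ with some base point. A *neck* is a limit space $(X,p)$ that is $\delta'$-close to $(\mathcal C,0)$, where $\delta'\ll\delta$. On $B(p,30)$ define
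$$\varepsilon(x)=\sup\big(\{0\}\cup\{\ell\in[\mathfrak r(x),1]:(x,\ell)\text{ is not standard}\}\big),$$
so that $\varepsilon\le\delta$. Put
$$\mathcal B=\bigcup_xB(x,\varepsilon(x)),\qquad \Omega=\{\mathfrak r>0,\ \varepsilon=0\}.$$
We call the balls $B(x,\varepsilon(x))$ *bad*. On a bad ball, $\mathfrak r\lesssim\varepsilon(x)$. The complement of $\Omega$ lies in $\mathcal B$ up to a null set.

### A harmonic map to the cone

Let $K\to\infty$ slowly as $\delta\to0$. For $x\in\Omega$ and $\mathfrak r(x)\le\ell\le1$, the region
$$\{x'\in B(x,K\ell):\mathfrak r(x')>\ell/K\}$$
is, after rescaling, smoothly close to the corresponding region of $\mathcal C$. The same holds for the enlarged region with $K^2$ in place of $K$. Let $\mathcal U$ be the union of the smaller regions, intersected with $B(p,10)$.

Averaging $\mathfrak r$ at scale $o(1)\mathfrak r$ gives a smooth function $r$ on the enlarged regions, $C^2$-close to $|z|$ in each. Thus
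$$r/\mathfrak r=1+o(1),\qquad|\nabla r|=1+o(1),\qquad r\Delta r=3+o(1).\tag{2.1}$$
Fix a cutoff $\chi$ on $\{\mathfrak r>0\}$ that equals $1$ on $\Omega$, is supported within distance $\mathfrak r/10$ of $\Omega$, and satisfies $|\nabla^j\chi|\lesssim r^{-j}$ for $j\le2$.

The flow of $\nabla r$ carries $\mathcal U$, through the enlarged regions, into $\{r\ge1\}$, which we identify with part of $\mathcal C$. Pull back by this map the flat $\mathbb C^2$-bundle associated with the $\Gamma$-cover of $\mathcal C\setminus\text{axis}$, and call the result $\mathcal V$. The model regions have fundamental group $\Gamma$, and the flow identifies these groups at consecutive dyadic scales. So on every model region, $\mathcal V$ is associated with an isomorphism $\pi_1\to\Gamma$. "Equivariant" always refers to this isomorphism.

Let $y=(y_1,\dots,y_4)$ be harmonic functions on $B(p,10)$ approximating the linear coordinates of $\mathcal C$. Let $z_0$ be the coordinate section of $\mathcal V$, transplanted from $\mathcal C$ and cut off in a thin neighbourhood of the axis. Let $z$ minimize the Dirichlet energy in $z_0+W^{1,2}_0(\mathcal U;\mathcal V)$, and extend it by zero. Comparison with $z(1-\varphi/|z|)_+$, for $\varphi\ge0$, shows that $|z|$ is subharmonic on $B(p,10)$.

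Put $\pi=(y,z)$. This is a map to $\mathcal C$, and on $\mathcal U$ it is locally a harmonic map to $\mathbb R^8$. As $\delta'\to0$, with the thin neighbourhood shrinking, $\pi$ converges to the identity of $\mathcal C$.

**Lemma 2.** *Take a sequence of necks with $\delta\to0$, points $x\in\Omega\cap B(p,4)$, radii $\ell\in[\mathfrak r(x),1]$, and matrices $T\in\mathrm{GL}(8)$ commuting with $\Gamma$. Rescale distances by $1/\ell$. After translating $y$ and multiplying by constants, a subsequence of $T\pi$ converges on $B(x,4)$ to a nonzero equivariant linear map. The convergence is uniform, and smooth off the axis.*

*Proof.* This is clear if $\ell$ stays bounded below, so assume $\ell\to0$. Let $I(t)^2$ be the infimum over $a\in\mathbb R^4$ of the mean of $|T\pi-(a,0)|^2$ on $B(x,t)$. We claim that for a large fixed $R$, small $\delta$, and $R\mathfrak r(x)\le t\le1$,
$$0<I(t)\le3I(t/2)\quad\Longrightarrow\quad I(t/2)\le3I(t/4).$$

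Otherwise let $R\to\infty$ and $\delta\to0$, and normalize $t=1$, $I(1/2)=1$. Subharmonicity gives local bounds. We obtain a locally bounded equivariant harmonic map off the axis, which extends across the axis. Its $z$-component has no constant term, so $I(t)^2=\sum_{j\ge1}c_jt^{2j}$ with $c_j\ge0$. The ratio $I(t)/I(t/2)$ is then strictly increasing or a constant power of $2$. This contradicts $I(1)\le3I(1/2)$ and $I(1/2)\ge3I(1/4)$.

The hypothesis of the claim holds at $t=1$, hence at all dyadic $t\ge R\ell$. Normalizing at a scale comparable to $R\ell$ gives a nonconstant entire harmonic limit with growth exponent at most $\log_23<2$. It is therefore affine. ∎

Consequently, on $\operatorname{supp}\chi\cap B(p,3)$,
$$r|\nabla d\pi|+r^2|\nabla^2d\pi|\le o(1)|d\pi|,\qquad|z|\lesssim r|d\pi|,\tag{2.2}$$
and the same holds for every $T\pi$.

### Charts

A *chart* is a triple $(x,\ell,T)$ with $x\in B(p,2)$, $100\,\mathfrak r(x)\le\ell\le1$, and $T$ as above. In a chart we rescale distances by $1/\ell$, replace $\pi$ by $\ell^{-1}T(\pi-(y(x),0))$, and write $B_t=B(x,t)$. Put
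$$u=\big(\langle d\pi^I,d\pi^J\rangle,\ \Phi(\nabla\pi^I,\nabla\pi^J,\nabla\pi^K,\nabla\pi^L)\big),$$
and let $u_0$ be its value on $\mathcal C$. Define
$$E=\operatorname{vol}(\mathcal B\cap B_1),\qquad D^2=\int_{\Omega\cap B_1}\mathfrak r^2\min(|u-u_0|,1)^2.$$
The chart is *small* if $D+E$ is sufficiently small.

In a small chart, the bad balls meeting $B_{3/4}$ have radius $O(E^{1/8})$. Hence
$$\mathfrak r\lesssim E^{1/8}\quad\text{on }\mathcal B\cap B_{3/4}.\tag{2.3}$$
By Lemma 2, $\pi$ is close to an isometry on $B_1$.

## 3. A smooth comparison orbifold

Where $u$ is close to $u_0$, the map $\pi$ is a local harmonic coordinate system, and
$$L(u)\partial u=0,\qquad g^{IJ}\partial_I\partial_Ju=Q(u)(\partial u,\partial u).\tag{3.1}$$
The first equation says that $d\Phi=0$, that the coordinates are harmonic, and that $\partial u$ is tangent to the $\mathrm{GL}(8)$-orbit of $u_0$. The second follows from $\nabla\Phi=0$ and $\nabla^*\nabla d\pi^I=0$. Extend $L$ and $Q$ smoothly and equivariantly off the orbit.

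The symbol of $L(u_0)$ is injective. To see this, let $\xi\ne0$. The restriction of $\Phi_0$ to $\xi^\perp$ has an open $\mathrm{GL}(7)$-orbit. So the tangent variations $\dot\Phi$ with $\xi\wedge\dot\Phi=0$ form a space of dimension $43-35=8$. This space contains the variations $\xi\wedge\iota_v\Phi_0$, on which the symbol of the harmonic gauge condition is $|\xi|^2v$. These variations therefore exhaust the space, and only $v=0$ satisfies the gauge condition.

Unit decomposable tensors thus stay a definite distance from $\ker L(u)$. This gives a refined Kato inequality, for some $c>0$ and all sections $U$:
$$|\nabla|U||^2\le(1-c)|\nabla U|^2+C|L(u)\partial U|^2.\tag{3.2}$$

Work in a small chart. Let $x'\in B_{1/2}$ and $\mathfrak r(x')\le\ell\le1/4$. Let $P$ be an equivariant polynomial of degree at most $N$, with coefficient norm $\|P-u_0\|$ small. Put $U=u-P\circ\pi$, and let $F_P=\min(1,|U|+r|\nabla U|)$ on $\Omega$ and $F_P=1$ elsewhere. Define
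$$M(\ell,P)=\Big(\ell^{-10}\int_{\Omega\cap B(x',\ell)}\mathfrak r^2\min(|U|,1)^2\Big)^{1/2}+\|P-u_0\|^2\ell^{N+1},$$
$$b(\ell)^2=\ell^{-8-2\alpha}\int_{\mathcal B\cap B(x',\ell)}\mathfrak r^{2\alpha}.$$

**Lemma 3.** *There is $\alpha\in(0,1)$, independent of $N$, with the following property. If $\delta$, $\|P-u_0\|$, $M$ and $b$ are small, then for $a\in\{0,\alpha\}$,*
$$\int_{B(x',\ell/2)}\mathfrak r^{2a}F_P^2\lesssim\int_{\mathcal B\cap B(x',\ell)}\mathfrak r^{2a}+\ell^{8+2a}M^2.\tag{3.3}$$
*Moreover, $\pi$ is close to an isometry on $B(x',\ell)$ at scale $\ell$, and*
$$\ell^j|\partial^jU|\lesssim M\quad\text{on }B(x',\ell/2)\cap\{\mathfrak r\ge\ell/100\},\qquad j\le N.\tag{3.4}$$

*Proof.* Rescale so that $\ell=1$. By compactness, every ball of radius $t\le1$ contains a ball of comparable radius on which $\mathfrak r\gtrsim t$. So smallness of $b$ forces the bad balls meeting $B(x',3/4)$ to be small. Lemma 2 now shows that $\pi$ is close to an isometry.

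Let $R_1,R_2$ be the errors obtained by substituting $P$ into (3.1). Their derivatives of orders $N$ and $N-1$, respectively, are sums of products of at least two derivatives of $P$, of total order $N+1$. These are $O(M)$. On a fixed ball away from the axis, subtracting (3.1) gives $\|R_i\|_{H^{-2}}\lesssim M$. Taylor's theorem and equivalence of norms on polynomials give
$$\|R_1\|_{C^N}+\|R_2\|_{C^{N-1}}\lesssim M\tag{3.5}$$
on the whole ball. Interior estimates give (3.4).

Fix a small $c_0$. Where $|U|\le2c_0$, (3.1) gives
$$|L(u)\partial U|\lesssim M+|\partial P||U|,$$
$$|\Delta U|\lesssim M+(|\partial u|+|\partial P|)|\nabla U|+(|\partial P|^2+|\partial^2P|)|U|.$$
By (2.2), the quantities $r|\partial u|$, $r|\nabla U|$ and $r^2|\nabla^2U|$ are as small as we like there.

Let $f$ be a smooth nondecreasing function of $|U|$, equal to $|U|$ below $c_0$ and constant above $2c_0$. Use (3.2) where $|U|<c_0$, and the smallness just noted elsewhere. With a fixed $c>0$ and with $\kappa>0$ as small as we like, we obtain
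$$\tfrac12\Delta f^2\ge(1+c)|\nabla f|^2+c\,1_{\{|U|<c_0\}}|\nabla U|^2-\kappa r^{-2}f^2-C_\kappa M^2.$$

Let $\psi$ be $\chi$ times a cutoff between $B(x',1/2)$ and $B(x',1)$. Put $w=\psi f$ and $\beta=2+2a$. Multiply the inequality by $\psi^2r^\beta$ and integrate. An additional cutoff near $r=0$ disappears in the limit because $f$ is bounded. Using (2.1) and Young's inequality, we get
$$\begin{aligned}&(1+\tfrac c2)\int r^\beta|\nabla w|^2-\Big(\tfrac{\beta(\beta+2)}2+3\kappa\Big)\int r^{\beta-2}w^2+c\int_{|U|<c_0}\psi^2r^\beta|\nabla U|^2\\&\qquad\lesssim\int r^\beta f^2|\nabla\psi|^2+M^2.\end{aligned}$$
Integrating $w^2\operatorname{div}(r^{\beta-1}\nabla r)$ by parts gives Hardy's inequality
$$\int r^\beta|\nabla w|^2\ge\Big(\tfrac{(\beta+2)^2}4-o(1)\Big)\int r^{\beta-2}w^2.$$
At $\beta=2$, both $\beta(\beta+2)/2$ and $(\beta+2)^2/4$ equal $4$. The factor $1+c/2$ therefore makes the left side coercive when $\alpha$ and $\kappa$ are small. Since $\nabla\chi=0$ on $\Omega$, (3.3) follows. ∎

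Fix $N$ with $(N-6)\alpha\ge52$.

**Lemma 4.** *Let $\delta$ and $e$ be small. Suppose that $D\le e$, that $\mathfrak r(x')\le\ell_*$, and that $b(\ell)\le e\ell^{N+1}$ for $\ell_*\le\ell\le1/4$. Then for each such $\ell$ there is $P$ with*
$$\|P-u_0\|\lesssim e,\qquad M(\ell,P)\lesssim e\ell^N.$$

*Proof.* Write $M_0$ for the integral term of $M$. We claim that there are $\theta,C>0$ with the following property. Under the smallness assumptions of Lemma 3, if $\mathfrak r(x')\le\theta\ell$, then some $\tilde P$ satisfies
$$\|\tilde P-P\|\lesssim\ell^{-N}M(\ell,P),\qquad M_0(\theta\ell,\tilde P)\le\theta^{N+1/2}M(\ell,P)+Cb(\ell).\tag{3.6}$$

Suppose this fails along a sequence in which $C\to\infty$ and all the small parameters tend to zero. Then $b/M\to0$, since otherwise $\tilde P=P$ works. Rescale so that $\ell=1$. By (3.3), (3.5) and interior estimates, a subsequence of $U/M$ converges off the axis to an equivariant $U_\infty$. We have $|z|^\alpha U_\infty\in L^2$, and $L(u_0)\partial U_\infty$ is bounded in $C^{N-1,1}$.

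Since $\alpha<1$, the function $|U_\infty|/|z|$ is integrable. The first-order equation therefore holds across the axis. Ellipticity bounds $U_\infty$ in $C^{N,3/4}$ on a smaller ball, independently of $\theta$.

Let $P_\infty$ be its Taylor polynomial of degree $N$ at the nearest point of the axis, and take $\tilde P=P+MP_\infty$. By (3.3), the region $\mathfrak r<\lambda$ contributes $O_\theta(\lambda^{2-2\alpha})$ to $M_0(\theta,\tilde P)^2/M^2$. Hence $\limsup M_0(\theta,\tilde P)/M\lesssim\theta^{N+3/4}$. For small $\theta$ this is a contradiction.

Now iterate (3.6) from $P=u_0$ at the scales $\ell_j=\theta^j/4$. As long as $\|P_j-u_0\|\le\sqrt e$, we get $M(\ell_j,P_j)\lesssim e\ell_j^{N+1/2}$. The increments are then $O(e\ell_j^{1/2})$, so $\|P_j-u_0\|\lesssim e$ and the induction continues. ∎

In a small chart choose a small positive $m\ge\sqrt E$, and put
$$s=m^{1/(N-6)},\qquad e=D+s^{1/4}.\tag{3.7}$$

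**Proposition 5.** *On the ball of radius $1/3$ in $\mathbb R^8$ there is a $\Gamma$-invariant $\mathrm{Spin}(7)$-structure $\hat\Phi$, with components $\hat u$ and $\|\hat\Phi-\Phi_0\|_{C^N}\lesssim e$, such that:*

*(a) Over $\{|z|\ge s\}$, the map $\pi$ is an isomorphism of $\mathrm{Spin}(7)$-structures. On the remaining set, called the tube, $\mathfrak r\lesssim s$.*

*(b) The function $F=F_{\hat u}$ satisfies $\|F\|_{L^2(B_{1/4})}\lesssim m$.*

*Proof.* By (2.3) and the choice of $N$, for $\ell\ge s$ we have
$$b(\ell)\lesssim m^{1+\alpha/4}\ell^{-5}\le s^{N+7}\ell^{-5}\le s\ell^{N+1}.$$
So Lemma 4 applies at every $x'$ down to the scale $\max(s,\mathfrak r(x'))$, and $\pi$ is close to an isometry at each of these scales. Applying this at the scale of the distance between two points shows that $\pi$ is injective on $\{\mathfrak r\ge s/5\}$. It is a local diffeomorphism there, with $|z|/\mathfrak r$ close to $1$. An open–closed argument shows that it covers $\{|z|\ge s/2\}$ in the ball of radius $1/3$. By (3.4), $\|u-u_0\|_{C^N}\lesssim e$ on this region.

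Cover the tube, with bounded overlap, by balls of radius $4s$ whose centres have $\mathfrak r\le2s$. Take the polynomials of Lemma 4 at these centres at scale $20s$. By (3.4) they agree with $u$ on $s/2\le|z|\le s$ up to $O(es^{N-j})$ in $j$ derivatives. Neighbouring polynomials therefore agree to the same order.

Patch these polynomials and $u$ with an invariant partition of unity at scale $s$, and project the result to the orbit of $u_0$. This defines $\hat u$ and proves (a). Summing (3.3) with $a=0$ gives $\int F^2\lesssim E+s^{2N}$, which is (b). ∎

Call a point of $X$ *good* if it has a neighbourhood as in the theorem. This is an open condition.

**Corollary 6.** *If $E=0$ in a small chart, its centre is good.*

*Proof.* Let $m\to0$. A subsequence of the $\hat\Phi$ converges in $C^{N-1}$ to an extension of $\pi_*\Phi$ across the axis. It is torsion-free and the coordinates are harmonic, so it is real-analytic. By (P1), $X$ is the metric completion of $\mathcal R$. ∎

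## 4. The quadratic identities

Say that a distribution is $O(K)$ if its value on $\varphi$ is $O(K\|\varphi\|_{C^5})$. In the next proposition, $\mathsf A$ plays the role of $|\zeta|^2$, and $\mathsf C_{ij}$ that of $\langle\partial_i\zeta,\partial_j\zeta\rangle$.

**Proposition 7.** *In a small chart, with $m,e$ as in (3.7), there are a distribution $\mathsf A$ and a symmetric matrix of distributions $\mathsf C$ on $\{|y|<1/20\}\subset\mathbb R^4$, both $O(m^2)$. With $\mathsf B=\frac12\nabla\mathsf A$, the following hold up to errors $O(em^2)$.*

1. *$\operatorname{tr}\mathsf C=\operatorname{div}\mathsf B$ and $\operatorname{div}\mathsf C=\frac12\nabla\operatorname{tr}\mathsf C$.*
2. *$\lambda^2\mathsf A+2\lambda\,\xi\cdot\mathsf B+\mathsf C(\xi,\xi)\ge0$ for all functions $\lambda$ and vector fields $\xi$ bounded in $C^5$.*
3. *$\mathsf A\ge c\,y_*(\operatorname{vol}|_{\mathcal B\cap B_{1/2}})$, with $c>0$.*
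4. *Suppose two small charts of one neck have comparable radii and $T_2T_1^{-1}=I+O(e)$, where $e$ and $m$ denote the larger values. Then their distributions agree where the charts overlap. Here $\mathsf A$ transforms like a volume and $\mathsf C$ like $\nabla^2\mathsf A$.*

*Proof.* All norms are $L^2$ norms, unless indicated, on balls that shrink finitely many times from $B_{1/4}$ to $B_{1/8}$.

**Step 0: subtracting the background.** Let $\tilde\chi$ be $\chi$ times a cutoff in $|u-u_0|$ that equals $1$ below $c_0$ and $0$ above $2c_0$. Put $\tilde z=\tilde\chi z$ and $\tilde\pi=(y,\tilde z)$. By (2.2) and (P3),
$$|d\tilde\pi|+\mathfrak r|\nabla^2\tilde z|\lesssim1,\qquad|\tilde z|\lesssim\mathfrak r.$$
Where $\tilde\chi\ne1$ we have $F\gtrsim1$.

For a covariant tensor $q$ built from $g,\Phi,y$, let $\hat q$ be the same tensor built from $\hat g,\hat\Phi,y$, and put
$$q'=q-\tilde\pi^*\hat q.$$
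Priming commutes with $d$, and $(dy_i)'=0$. The tensors $g'$ and $\Phi'$ are $O(F)$. So is $|\tilde z|\,|\nabla^2\tilde z-\tilde\pi^*\hat\nabla^2z|$.

The torsion of $\hat\Phi$ and the $\hat g$-Laplacians of the coordinates vanish for $|z|\ge s$. By the $C^N$ bound they are $O(s^{N-2})$, as are their first derivatives and $\operatorname{Ric}\hat g$. Add $m1_{\rm tube}$ to $F$. Then these errors are $O(eF)$, and still $\|F\|\lesssim m$.

We use two rules. First, suppose $q=\mathsf a\cdot k$, where the coefficient $\mathsf a$ is a smooth natural function of $(g,\Phi,dy)$. Then
$$q'=\mathsf a\cdot k'+O(F|\hat k|).\tag{4.1}$$
Second, put $H_i=\nabla^2y_i$. For an invariant function $f$ bounded in $C^2$ and an invariant one-form $w$ bounded in $C^1$, the chain rule gives
$$\Delta\tilde\pi^*f-\tilde\pi^*\hat\Delta f=O(F),\qquad\nabla\tilde\pi^*w-\tilde\pi^*\hat\nabla w=O(F+|H'|).\tag{4.2}$$
Here we used that $\partial_zf$ and the $dz$-components of $w$ are $O(|z|)$, by invariance.

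Call a tensor *negligible* if its norm is $O(em)$. Write $q_1\approx q_2$ if $q_1-q_2$ is negligible. Write $q_1\equiv q_2$ if $q_1-q_2=k_1+dk_2$ with $k_1,k_2$ negligible and $k_2$ bounded. Stokes' theorem gives the div–curl rule: if $q_1\equiv q_2$ and $\|q\|+\|dq\|\lesssim m$, then
$$\int\varphi\,(q_1-q_2)\wedge q=O(em^2\|\varphi\|_{C^1}).\tag{4.3}$$
Test functions $\varphi(y)$ are multiplied by a fixed cutoff in $|\tilde z|$ that equals $1$ on the tube.

**Step 1: the Hessians.** For a symmetric tensor $k$, write $k\diamond q=\sum_Ik(e_I)\wedge\iota_{e_I}q$, where $e_I$ is an orthonormal frame. Then $d\iota_{\nabla f}\Phi=\nabla^2f\diamond\Phi$. On trace-free tensors, $k\mapsto k\diamond\Phi$ is a multiple of an isometry onto the anti-self-dual four-forms [J].

Write $\iota_i=\iota_{\nabla y_i}$ and $\gamma_i=\iota_i\Phi$. Since $\hat H=O(e)$,
$$\gamma_i'=O(F),\qquad d\gamma_i'=H_i'\diamond\Phi+O(eF),\qquad\operatorname{tr}H_i'=O(eF).$$
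So $d\gamma_i'$ is anti-self-dual up to $O(eF)$. The identity
$$\int\varphi^2d\gamma_i'\wedge d\gamma_i'=-2\int\varphi\,d\varphi\wedge\gamma_i'\wedge d\gamma_i'$$
now gives $\|H'\|\lesssim m$.

**Step 2: algebraic relations.** Put $G_{ij}=\langle dy_i,dy_j\rangle-\delta_{ij}$ and
$$\mathfrak d=\big((G_{ij})_{i,j\le3},\ \iota_3\iota_2\iota_1\Phi-dy_4\big).$$
As a function of the four vectors $\nabla y_i$, this vanishes exactly on orthonormal Cayley frames, and it is a submersion there.

By (4.1) and (4.2), $|\nabla\mathfrak d'|\lesssim|H'|+F$. Since $\mathfrak d'$ is supported in the tube, the Poincaré inequality on balls of radius $O(s)$ gives $\|\mathfrak d'\|\lesssim sm$.

A natural expression in $(g,\Phi,dy)$ that vanishes on orthonormal Cayley frames has the form $\mathsf a\cdot\mathfrak d$, by Hadamard's lemma and averaging over $\mathrm{Spin}(7)$. Since $\hat{\mathfrak d}=O(e)$, (4.1) shows that *the prime of any such expression is negligible*. In particular $G'\approx0$.

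Put
$$\eta_1=dy_{12}+dy_{34},\qquad\eta_2=dy_{13}-dy_{24},\qquad\eta_3=dy_{14}+dy_{23},$$
$$\nu=*dy_{1234},\qquad\Theta=\sum_idy_i\wedge\gamma_i.$$
On an orthonormal Cayley frame,
$$\Phi=dy_{1234}+\nu+\sum_a\eta_a\wedge\varpi_a,$$
where $\iota_i\varpi_a=0$, and $\varpi_a$ differs from $\iota_{a+1}\iota_1\Phi$ by a constant form in the $dy_i$. Define
$$\zeta_a=(\iota_{a+1}\iota_1\Phi)',\qquad\Psi=\sum_a\eta_a\wedge\zeta_a,\qquad\Psi_i=\sum_a(\iota_{\partial_i}\eta_a)\wedge\zeta_a,$$
where $\iota_{\partial_i}$ is contraction on $\mathbb R^4$. Then $\|\zeta_a\|+\|d\zeta_a\|\lesssim m$, and
$$\gamma_i'\approx\Psi_i,\qquad\Theta'\approx2\Psi,\qquad\Phi'\approx\Psi+\nu'.\tag{4.4}$$

**Step 3: a radial potential.** Let $\hat\rho=|z|^2/2$. Solve
$$\Delta v=\tilde\pi^*\hat\Delta\hat\rho-\Delta\tilde\pi^*\hat\rho,\qquad v\in W^{1,2}_0(B_{1/4}),$$
and put $\rho=\tilde\pi^*\hat\rho+v$. Extend the prime notation to expressions involving $\rho$. Thus $(d\rho)'=dv$ and $(\Delta\rho)'=0$.

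The source is $O(F)$, and it is supported in the tube, which has volume $O(s^4)$. The Sobolev inequality and (P3) give
$$\|\nabla v\|\lesssim s^{1/2}m,\qquad\|\nabla v\|_\infty\lesssim s,\qquad\|\nabla^2v\|\lesssim m.$$
In particular $|\nabla\rho|\lesssim s$ on the tube. Put
$$\sigma=\nabla^2\rho-g+\sum_idy_i^2.$$
Then $\hat\sigma=O(e)$ and $\sigma'=\nabla^2v+O(F)$, so $\|\sigma'\|\lesssim m$.

Let $K_i=\langle d\rho,dy_i\rangle$. We have $\|K_i'\|_\infty\lesssim s$ and $\|K_i'\|\lesssim s^{1/2}m$. Bochner's formula reads
$$\Delta K_i=2\langle\nabla^2\rho,H_i\rangle+\langle d\Delta\rho,dy_i\rangle.$$
Subtracting the background and using (4.2),
$$|\Delta K_i'|\lesssim|\sigma'||H'|+|\sigma'|+|H'|+F.$$
Testing with a cutoff times $K_i'$ gives $\|dK_i'\|^2\lesssim s^{1/2}m^2$. So $dK_i'\approx0$. Now
$$\sigma(\nabla y_i)=dK_i-H_i(\nabla\rho)+\sum_jG_{ij}dy_j,\qquad\operatorname{tr}\sigma=\Delta\rho-4+\operatorname{tr}G.$$
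Since $H'$ is supported in the tube, $(d\rho\otimes H)'\approx0$. Hence
$$(\sigma(\nabla y_i))'\approx0,\qquad(\operatorname{tr}\sigma)'\approx0.\tag{4.5}$$

**Step 4: closed and anti-self-dual representatives of $\Psi$.** Since $\iota_i\nu=0$,
$$d\iota_{\nabla\rho}\nu=4\nu+(\operatorname{tr}\sigma)\nu-*(\sigma\diamond dy_{1234})+\mathsf a\cdot(d\rho\otimes H).$$
The term $\sigma\diamond dy_{1234}$ involves $\sigma$ only through the $\sigma(\nabla y_i)$. By (4.5), $d(\iota_{\nabla\rho}\nu)'\approx4\nu'$.

Both $(\iota_{\nabla\rho}\nu)'$ and $(\iota_{\nabla\rho}\Phi)'$ are $O(|\nabla v|+sF)$, hence negligible. Therefore $\nu'\equiv0$. Put
$$\Xi=d\iota_{\nabla\rho}\Phi-4\Phi+\Theta,$$
which on $X$ equals $\sigma\diamond\Phi$. From (4.4),
$$\Psi\equiv\Phi'\equiv-\tfrac12\Xi',\qquad d\Psi_i\equiv d\gamma_i'.\tag{4.6}$$
Here $d\Phi'\approx0$, $\ \Xi'\approx\sigma'\diamond\Phi$, and $\|d\Xi'\|\lesssim m$. Both $\Xi'$ and $d\gamma_i'$ are anti-self-dual up to negligible terms.

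**Step 5: proof of (1) and (2).** Define
$$\mathsf A(\varphi)=-\int\varphi\,\Psi\wedge\Psi,\qquad\mathsf C_{ij}(\varphi)=-\int\varphi\,d\Psi_i\wedge d\Psi_j,$$
$$\mathsf M_{kij}(\varphi)=-\int\varphi\,dy_k\wedge\Psi_i\wedge d\Psi_j,\qquad\mathsf J_{ca,j}(\varphi)=-\int\varphi\,\zeta_c\wedge d\zeta_a\wedge\iota_{\partial_j}dy_{1234}.$$
These are $O(m^2)$. Stokes' theorem gives the exact identities
$$\mathsf B_j=2\sum_a\mathsf J_{aa,j},\qquad\mathsf C_{ij}=\sum_k\partial_k\mathsf M_{kij}.$$

In the rest of this step, equalities hold modulo $O(em^2)$. Pair $\Psi\equiv\Phi'$ with the closed form $d(\varphi\,dy_k\wedge\zeta_c)$ and use $d\Phi'\approx0$. This gives $\int\varphi\,dy_k\wedge\zeta_c\wedge d\Psi=0$, that is,
$$\sum_{a,j}(\eta_a)_{kj}\mathsf J_{ca,j}=0\qquad\text{for all }c,k.\tag{4.7}$$
Next use $dy_l\wedge\iota_{\partial_j}\eta_a=\delta_{jl}\eta_a-\iota_{\partial_j}(dy_l\wedge\eta_a)$. The contribution of the last term vanishes by (4.7). So for every constant two-form $\beta$ in the $dy_i$,
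$$-\int\varphi\,\beta\wedge\zeta_c\wedge d\Psi_j=\sum_a\frac{\beta\wedge\eta_a}{dy_{1234}}\,\mathsf J_{ca,j}(\varphi).$$
In particular,
$$-\int\varphi\,\Psi\wedge d\Psi_j=\mathsf B_j(\varphi),\qquad\mathsf M_{kij}=\sum_{a,c,l}(\eta_c)_{il}(\eta_a)_{kl}\mathsf J_{ca,j}.$$

The matrices $\eta_a$ are anticommuting complex structures. Together with (4.7), this gives
$$\mathsf M_{kij}+\mathsf M_{ikj}=\delta_{ik}\mathsf B_j,\qquad\sum_j\mathsf M_{jij}=0.$$
Thus $\sum_i\mathsf M_{kii}=\mathsf B_k$, and so $\operatorname{tr}\mathsf C=\operatorname{div}\mathsf B$. Since $\mathsf B$ is a gradient,
$$\sum_i\partial_i\mathsf C_{ij}=\sum_{i,k}\partial_i\partial_k\mathsf M_{kij}=\tfrac12\Delta\mathsf B_j=\tfrac12\partial_j\operatorname{tr}\mathsf C.$$
This proves (1). By (4.3), (4.6) and anti-self-duality,
$$\big(\lambda^2\mathsf A+2\lambda\,\xi\cdot\mathsf B+\mathsf C(\xi,\xi)\big)(\varphi)=\int\varphi\,\Big|-\tfrac\lambda2\Xi'+\sum_i\xi_i\,d\gamma_i'\Big|^2.$$
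This proves (2). It also gives, for $\varphi\ge0$,
$$\mathsf A(\varphi)\ge c\int\varphi|\sigma'|^2-O(em^2).\tag{4.8}$$

**Step 6: proof of (3).** We claim that there are $R,c>0$, depending on $\delta$, such that every bad ball $B(x',\varepsilon)$ under consideration satisfies
$$\int_{B(x',R\varepsilon)}\big(|\sigma|^2+|G|^2+s^2|H|^2\big)\ge c\,\varepsilon^8.\tag{4.9}$$
The claim uses only that $y$ and $\rho$ are smooth on $\mathcal R$, that $R\varepsilon\le s$, and that $|\nabla\rho|\lesssim s$ on the ball.

Suppose it fails. Rescale so that $\varepsilon=1$, and let $R\to\infty$ and $c\to0$. We get a limit space $X_\infty$ with volume ratio bounded below in terms of $\Gamma$. It is not $\mathbb R^8$, because $\mathfrak r(x')\le1$. The $y_i$ converge to functions with parallel orthonormal gradients, so $X_\infty$ splits off $\mathbb R^4$. It cannot split off $\mathbb R^5$. Indeed, by (P2) the other factor would be a smooth flat 3-manifold with Euclidean volume growth, hence $\mathbb R^3$.

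Fix a small ball in the regular part of $X_\infty$. Subtract from $\rho$ a combination $a\cdot y$ so that its gradient becomes $L^2$-orthogonal to the $\nabla y_i$ on this ball. In the rescaled units $|a|\lesssim s$, so the Hessian changes by $a\cdot H$, which tends to zero in $L^2$.

If the new gradients were unbounded on the ball, normalizing them would produce a fifth splitting function. So they are bounded, and we obtain a limit $\rho_\infty$ with $\nabla^2(\rho_\infty+|y|^2/2)=g$. By (P4) and Lemma 1, $X_\infty=\mathcal C_{\Gamma'}$.

Only finitely many $\Gamma'$ can occur, and $(x',2)$ is standard. For small $\delta$ this forces $\mathcal C_{\Gamma'}=\mathcal C$. But then $(x',\ell)$ is eventually standard for all $\ell\in[1/2,1]$, contradicting $\varepsilon=1$. This proves (4.9).

The background tensors $\hat\sigma,\hat G,\hat H$ are $O(e)$. For small $e$, (4.9) therefore holds with $\sigma',G',H'$ and a smaller $c$. Apply Vitali's covering lemma to the balls $B(x',R\varepsilon)$. On each of them $\varphi$ varies by $O(s\|\varphi\|_{C^1})$. Since $G'$ and $sH'$ are negligible, (4.8) gives (3).

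**Step 7: proof of (4).** The two comparison structures are bounded in $C^N$ and agree outside a tube of radius $O(s)$. They therefore differ by $O(s^{N-1})$ in $C^1$.

Join the two cutoffs $\tilde\chi$ linearly. The resulting homotopy of maps $\tilde\pi$ has bounded differential. It moves points by $O(s)$, and only on a set of volume $O(m^2)$. By the homotopy formula, each $\zeta_a$ changes by a form $\equiv0$.

Finally, the linear change $I+O(e)$ changes the constant coefficients by $O(e)$. Now apply (4.3). ∎

## 5. Unique continuation

**Proposition 8.** *Let $\mathfrak r(x)=0$, and let $x$ be the centre of charts in one neck with radii tending to zero and $D\to0$. If $\operatorname{vol}(\mathcal B\cap B(x,\ell))=O(\ell^j)$ for every $j$, then $x$ is good.*

*Proof.* Take one of these charts, of very small radius, as the unit chart. Put $\mu=y_*(\operatorname{vol}|_{\mathcal B\cap B_{3/4}})$, and write $\mathbb B_t(a)$ for balls in $\mathbb R^4$.

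Lemma 4 applies at $x$ at all scales, and its polynomials converge. The $\Gamma$-fixed structures near $u_0$ form one local orbit of the centralizer of $\Gamma$. So we may adjust $T$ to make the limit polynomial equal to $u_0$ at the origin.

Since $\pi$ is close to an isometry at every scale about $x$, the measure $\mu$ vanishes to infinite order at $0$. Put $J=8N+8$. We may assume $\mu(\mathbb B_{2t}(0))\le t^{J+1}$ for $t\le1$. Consider the statement
$$\mathrm P(\tau,R):\qquad\mu(\mathbb B_\ell(a))\le\ell^J\quad\text{whenever }|a|\le R\text{ and }|a|/\tau\le\ell\le1.$$
For each $\tau$ it holds for some $R>0$. We prove that, for $\tau$ above and $R$ below fixed thresholds,
$$\mathrm P(\tau,R)\ \Longrightarrow\ \mathrm P\big(2\tau,(1-\tau^{-1/2})R\big).\tag{5.1}$$
On iterating (5.1), the radii have a positive limit. So $\mu$ vanishes near $0$, and Corollary 6 finishes the proof. All constants below are independent of $\tau$ and $R$.

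**Charts at scale $|a|/\tau$.** Assume $\mathrm P(\tau,R)$. For $0<|a|\le R$ put $\ell_a=|a|/\tau$.

Suppose $|y(x')-a|+\mathfrak r(x')\le\ell/100$ with $\ell\ge\ell_a$. At scales $\ell'\ge\ell$ we have both $b(\ell')\lesssim(\ell')^{(J-8)/2}$ and $b(\ell')\lesssim E^{1/2}(\ell')^{-4}$. Their geometric mean shows that Lemma 4 applies at $x'$ down to scale $\ell$. Thus $\pi$ is close to an isometry at that scale, and we can choose a centre of the same kind for the scale $\ell/10$. By induction there is such a centre $x_a$ for the scale $\ell_a$.

By $\mathrm P(\tau,R)$, every point of $\mathcal B\cap B_{3/4}$ over $\mathbb B_{\ell_a/30}(a)$ has $\mathfrak r\ll\ell_a$. Near-isometry at the larger scales then places it in $B(x_a,\ell_a/2)$.

Let $P_a$ be the polynomial at scale $\ell_a$. Choose $T_a$, as a fixed smooth function of $P_a(a,0)$, to normalize this value to $u_0+O(\ell_a)$. Comparing polynomials with $u$ on overlaps, by (3.4), gives
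$$T_a=I+O(|a|),\qquad T_a-T_{a'}=O(\ell_a)\quad\text{if }|a-a'|\lesssim\ell_a.$$

The chart $(x_a,\ell_a,T_a)$ has $D\lesssim\ell_a$. In it take $m^2=\ell_a^{-8}\mu_a$, where $\mu_a=\mu(\mathbb B_{C\ell_a}(a))$. If this is zero, use an arbitrarily small positive number instead. By the choice of $J$, this chart has $e\lesssim\ell_a$.

Choose a cover by balls $\mathbb B_{\ell_a/40}(a)$ with bounded overlap. Transfer the distributions of Proposition 7 to the fixed coordinates $y$, and patch them by a partition of unity. This gives $\mathsf A$, $\mathsf C$ and $\mathsf B=\frac12\nabla\mathsf A$ on $0<|y|<R$.

Patch the $y$-blocks of the matrices $(T_a^{\top}T_a)^{-1}$ in the same way. Multiply the result by a scalar function to obtain a matrix field $\mathfrak a$ with $\mathfrak a(y,y)=|y|^2$. Then $\mathfrak a=I+O(|y|)$, and $|\partial^j\mathfrak a|\lesssim\ell_a^{1-j}$ near $a$ for $j\ge1$.

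Consider test functions near $a$ that are bounded in $C^5$ at scale $\ell_a$. On these, Proposition 7 gives $\mathsf A=O(\mu_a)$, $\mathsf C=O(\ell_a^{-2}\mu_a)$, and
$$\begin{aligned}\operatorname{tr}(\mathfrak a\mathsf C)-\operatorname{div}(\mathfrak a\mathsf B)&=O(\ell_a^{-1}\mu_a),\\ \operatorname{div}(\mathfrak a\mathsf C)-\tfrac12\nabla\operatorname{tr}(\mathfrak a\mathsf C)&=O(\ell_a^{-2}\mu_a).\end{aligned}\tag{5.2}$$
Also $\mathsf A\ge c\mu-O(\ell_a\mu_a)$, and positivity holds with error $O(\ell_a\mu_a(|\lambda|+|\xi|/\ell_a)^2)$.

**A Carleman estimate.** Let a dot denote $d/d\log|y|$. Put $\xi=\mathfrak ay$, so that $\xi\cdot y=|y|^2$ and $\partial\xi=I+O(|y|)$. Put
$$\psi=-\tau(1-|y|^{1/2}),\qquad V=|y|^{-4-2\tau}\exp(4\tau|y|^{1/2}),$$
so that $\dot V=(2\psi-4)V$. In test functions, cut $V$ off between the radii $R(1-2/\tau)$ and $R(1-1/\tau)$. Let $w$ solve $\dot w=-|y|^2V$ and vanish near $|y|=R$. Then $w\lesssim|y|^2V/\tau$.

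Write $\mathcal E$ for any term bounded by a constant times
$$\tau\int_{|y|\le R}|y|V\,d\mu+\tau^2V(R)\,\mu(\mathbb B_{2R}(0)).$$
The weight $V$ changes by a bounded factor on each ball $\mathbb B_{C\ell_a}(a)$. Each error below is $O(\tau|a|V(a)\mu_a)$ per ball, or comes from the outer cutoff, and so is of this form. A cutoff at the origin contributes nothing in the limit, because $\mu$ vanishes to infinite order there.

Test the second equation of (5.2) with $w\xi$:
$$\int\Big(V\mathsf C(\xi,\xi)+(w+\tfrac12\dot w)\operatorname{tr}(\mathfrak a\mathsf C)\Big)=\mathcal E.$$
Test the first with $w+\frac12\dot w$, whose dot derivative is $-|y|^2V\psi$. Together these give
$$\int V\big(\mathsf C(\xi,\xi)+\psi\,\xi\cdot\mathsf B\big)=\mathcal E.$$
Subtracting this from the positivity inequality with $\lambda=\psi$ gives
$$\int V(\psi^2\mathsf A+\psi\,\xi\cdot\mathsf B)\ge-|\mathcal E|.$$
Since $\mathsf B=\frac12\nabla\mathsf A$,
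$$\int V\psi\,\xi\cdot\mathsf B=-\int V(\psi^2+\tfrac12\dot\psi)\mathsf A+\mathcal E.$$
Hence $\int V\dot\psi\,\mathsf A\le|\mathcal E|$.

Now $\dot\psi=\frac12\tau|y|^{1/2}$. Use the lower bound for $\mathsf A$, and absorb the first error term when $R$ is small. We obtain
$$\int_{|y|\le R}|y|^{1/2}V\,d\mu\lesssim\tau V(R)R^{J+1}.$$
It follows that $\mu(\mathbb B_t(0))\lesssim\tau(t/R)^{\tau-1}R^J$ for $t\le R$.

Take $|a|\le(1-\tau^{-1/2})R$ and $t=(1+1/\tau)|a|$. For large $\tau$,
$$\mu(\mathbb B_{\ell_a}(a))\le C\tau(1-\tfrac12\tau^{-1/2})^{\tau-1-J}t^J\le(|a|/2\tau)^J.$$
This proves (5.1). ∎

## 6. The frequency function

Fix a smooth radial function $\phi\ge0$ on $\mathbb R^4$, positive exactly on the open unit ball. Put $\phi_t(y)=\phi(y/t)$ and
$$h(t)=t^{-4}\mathsf A(\phi_t).$$
A dot now denotes $d/d\log t$.

Suppose first that (1) and (2) of Proposition 7 hold exactly. Let $\tilde\phi_t$ be the compactly supported radial function with $\nabla\tilde\phi_t=-2t^{-2}\phi_ty$. Then
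$$\dot h=2t^{-4}\int\phi_t\,y\cdot\mathsf B=t^{-2}\int\tilde\phi_t\operatorname{tr}\mathsf C.$$
Differentiate the last expression, and test $\operatorname{div}\mathsf C=\frac12\nabla\operatorname{tr}\mathsf C$ with $\tilde\phi_ty$. This gives
$$\ddot h=4t^{-4}\int\phi_t\,\mathsf C(y,y).$$
Therefore, for every real $\lambda$,
$$\lambda^2h+2\lambda\dot h+\ddot h=t^{-4}\int\phi_t\big(\lambda^2\mathsf A+4\lambda\,y\cdot\mathsf B+4\mathsf C(y,y)\big)\ge0.\tag{6.1}$$
That is, $t^\lambda h(t)$ is convex in $\log t$.

In a small chart the same computation holds up to $O(em^2)$, for $\lambda$ bounded and $t$ in a compact subset of $(0,1/20)$.

**Lemma 9.** *Suppose (1) and (2) of Proposition 7 hold exactly on a ball, and $\mathsf A\ne0$. Then the set of points $a$ with $\mathsf A(\mathbb B_t(a))=O(t^7)$ has dimension at most $2$.*

*Proof.* By positivity, $\mathsf A,\mathsf B,\mathsf C$ are measures. Define $h_a$ as above with centre $a$. By (6.1), $\log h_a$ is convex in $\log t$ wherever $h_a>0$. So $h_a$ cannot vanish at one radius and be positive at a larger one. By connectedness, every $h_a$ is positive.

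The frequency $\dot h_a/h_a$ is nondecreasing in $t$. On the set in question, its limit as $t\to0$ is at least $3$.

Fix $\kappa>0$ and $\Lambda$. We claim that there is $\kappa'>0$ with the following property. For any such solution on $\mathbb B_{10}(0)$ and any $d\in[3,\Lambda]$, the points $a\in\mathbb B_1(0)$ whose frequency is within $\kappa'$ of $d$ for all $t\le8$ lie within $\kappa$ of a 2-plane.

Suppose not. Normalize $h_a(8)=1$ at one of these points and pass to a limit. The frequency bound makes the limit nonzero. It has constant frequency $d$, for $t<6$, at four affinely independent points. At each of them, equality holds in (6.1) with $\lambda=-d$. Positivity then gives, on $\mathbb B_4(0)$,
$$2(y-a)\cdot\mathsf B=d\,\mathsf A,\qquad2\,\mathsf C(y-a)=d\,\mathsf B.$$

Choose coordinates in which the four points span $\{y_1=0\}$. Subtracting these equations shows that only $\mathsf B_1$ and $\mathsf C_{11}$ are nonzero. Hence $\mathsf A=c_\pm|y_1|^d$ on the two sides of the hyperplane, with no mass on it, and $\mathsf C_{11}=d^2\mathsf A/(4y_1^2)$. But
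$$\mathsf C_{11}=\tfrac12\Delta\mathsf A=\frac{d(d-1)}{2y_1^2}\mathsf A.$$
So $d=2$, a contradiction. This proves the claim.

Our set is a countable union of pieces to which the claim applies at all small scales. In each small ball of radius $t$, such a piece is covered by $C\kappa^{-2}$ balls of radius $4\kappa t$. Iterating bounds its dimension by $\log(C\kappa^{-2})/\log(1/4\kappa)$. Let $\kappa\to0$. ∎

## 7. Proof of the theorem

Let $d_\Gamma(x,\ell)$ be the pointed Gromov–Hausdorff distance from $(X,d/\ell,x)$ to $(\mathcal C_\Gamma,0)$. When it is small, this rescaled space is a neck. Let $E(x,\ell)$ be the volume of the bad set in its unit ball.

If $d_\Gamma(x,\cdot)$ is small on $[\ell,\ell']$, the necks at $\ell$ and $\ell'$ have the same bad set in $B(x,\ell)$, because all the intervening scales are standard.

**Proposition 10.** *Suppose $x$ is not good, and fix $\Gamma\ne1$. There is $\Lambda=\Lambda(x,\Gamma)$ with the following property. If $\ell<1/\Lambda$, $0<t\le1$, and $d_\Gamma(x,\cdot)<1/\Lambda$ on $[t\ell,\ell]$, then $E(x,\ell)>0$ and*
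$$\Lambda^{-1}t^\Lambda\le\frac{E(x,t\ell)}{E(x,\ell)}\le\Lambda t^{-1}.$$

*Proof.* The statement is vacuous for large $\Lambda$ unless $\mathcal C_\Gamma$ is a tangent cone at $x$. So assume it is. Then $\mathfrak r(x)=0$.

**A recursion.** Fix a small $q\le1/4$. Consider a finite or infinite string of scales $\ell_j=q^j\ell_0$ over whose range $d_\Gamma(x,\cdot)\le2\delta_1$. Work in the neck at $\ell_0$, and start with $T_0=I$.

Given a small chart $(x,\ell_j,T_j)$, Corollary 6 gives $E_j>0$. Take $m^2=E_j$, so that $e_j=D_j+E_j^\gamma$ with $\gamma=1/(8N-48)$. Choose $T_{j+1}$ to normalize $\hat u(0)$ to $u_0$. For small $q$, Proposition 5 gives
$$T_{j+1}T_j^{-1}=I+O(e_j),\qquad D_{j+1}\le\tfrac12D_j+CE_j^\gamma.\tag{7.1}$$
So all these charts are small, and $\sup e_j\to0$ as $\delta_1\to0$.

Let $h_j$ be $h(1/40)$ in the $j$-th chart. Proposition 7 gives
$$cE_{j+1}-Ce_jE_j\le h_j\le CE_j.\tag{7.2}$$
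Part (4) of that proposition and the approximate form of (6.1) give, uniformly for $\varrho$ in compact subsets of $(0,\infty)$,
$$2\varrho h_{j+1}\le h_j+\varrho^2h_{j+2}+O(e_jE_j).\tag{7.3}$$

Suppose $E_{j_0}\le\Lambda_0E_{j_0+2}$, and that $\sup_{j\ge j_0}e_j$ is small in terms of $\Lambda_0$. Put $\varrho_j=h_j/h_{j+1}$. We claim that for $j\ge j_0$, with constants depending on $\Lambda_0$,
$$h_j\asymp E_j,\qquad\varrho_j\asymp1,\qquad\varrho_{j+1}\le(1+Ce_j)\varrho_j.\tag{7.4}$$

The first two statements hold at $j_0$ by (7.2). Let $\Lambda_1=2\max(2,\varrho_{j_0})$. As long as $\varrho_j\le\Lambda_1$, (7.2) gives
$$cE_{j+1}\le2h_j\le2\Lambda_1h_{j+1}.$$
This propagates the first statement with a fixed constant, and it bounds $\varrho_j$ below. Taking $\varrho=\varrho_j$ in (7.3) gives the third statement.

On a run of indices with $\varrho_j\ge2$, the $E_j$ decay geometrically. By (7.1), $\sum e_j\lesssim\sup e_j$ on that run, so $\varrho_j$ increases by a factor at most $3/2$. Hence $\varrho_j$ never exceeds $\Lambda_1$. This proves (7.4).

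The same summability holds on a run with $\varrho_j\le1/2$, where the $E_j$ grow geometrically. Consequently,
$$\text{if }\varrho_j\le q\text{ for some }j\ge j_0,\text{ then }\varrho_i\le2q\le\tfrac12\text{ for all later }i.\tag{7.5}$$

It remains to find $j_0$ and to exclude $\varrho_j\le q$. The bounds $q<\varrho_j\le\Lambda_1$ then give the proposition, since $\ell^8E(x,\ell)$ is monotone.

**Case 1: $d_\Gamma(x,\ell)\to0$ as $\ell\to0$.** The string is infinite and $e_j\to0$. By Proposition 8, the $E_j$ do not decay faster than every geometric sequence. So for some $\Lambda_0$ there are arbitrarily large admissible $j_0$. By (7.5), $\varrho_j\le q$ would force $E_j\to\infty$, which is impossible.

**Case 2: $\limsup_{\ell\to0}d_\Gamma(x,\ell)>0$.** Choose $\delta_1$ below this limit superior and small enough for $\Lambda_0=2$. Consider a component of $\{\ell:d_\Gamma(x,\ell)<\delta_1\}$ at very small scales.

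All tangent cones at $x$ are metric cones, so $d_\Gamma(x,\cdot)$ varies arbitrarily slowly in $\log\ell$ as $\ell\to0$. The component therefore extends at both ends, by as many steps as we wish, with $\delta_1/2\le d_\Gamma\le2\delta_1$ on the extensions.

There are $J_0$ and $c_1>0$ such that any $J_0$ consecutive steps of an extension include one with $E_j\ge c_1$. Otherwise (7.1) would give charts with $D+E\to0$ at scales tending to zero. By Proposition 5, the resulting tangent cone agrees with $\mathcal C_\Gamma$ near its vertex, hence everywhere. This contradicts $d_\Gamma\ge\delta_1/2$.

It follows that a long upper extension contains an index with $E_{j_0}\le2E_{j_0+2}$. Suppose $\varrho_j\le q$ somewhere in the component. By (7.5), the $E_i$ then grow geometrically throughout the long lower extension. They are bounded, so the first $J_0$ of them are less than $c_1$. This is a contradiction. ∎

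**The Spin(7) case.** Let $Z$ be the closed set of points that are not good. Suppose $\mathcal H^d(Z)>0$ for some $d>2$.

By (P1) we may discard $\mathcal S_2$. By Lemma 1, each remaining point has a tangent cone $\mathcal C_\Gamma$ with $\Gamma\ne1$. A countable decomposition gives a subset $Z'$ with $\mathcal H^d(Z')>0$ on which the volume density is a constant $1/k$, and on which Proposition 10 holds with a single $\Lambda$ for all $\Gamma$ of order $k$.

By the density theorem for Hausdorff content, there are $x\in Z'$ and $\ell_i\to0$ with
$$\mathcal H^d_\infty\big(Z'\cap B(x,\ell_i/100)\big)\ge c\,\ell_i^d.$$
Pass to a tangent cone $X_\infty$, and to a Hausdorff limit $Z_\infty$ of these rescaled sets. Then $\mathcal H^d_\infty(Z_\infty)>0$.

At each point of $Z_\infty$, all volume ratios are at most $1/k$, which is the asymptotic volume ratio of $X_\infty$. By Bishop–Gromov rigidity, each such point is a vertex. Since $d>2$, the cone splits off $\mathbb R^3$. So $X_\infty=\mathcal C_\Gamma$ with $|\Gamma|=k$, and $Z_\infty$ lies on its axis.

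In the neck at $(x,\ell_i)$, take the unit chart with $T=I$ and $m^2=E(x,\ell_i)$. Then $e\to0$. A subsequence of $m^{-2}(\mathsf A,\mathsf C)$ converges to an exact solution $(\mathsf A_\infty,\mathsf C_\infty)$ of (1) and (2) in Proposition 7. By (3) and the lower bound in Proposition 10, $\mathsf A_\infty\ne0$.

Let $a\in Z_\infty$ be a limit of points $x_i\in Z'$, and fix a small $t$. Then $d_\Gamma(x_i,\cdot)\to0$ on $[t\ell_i,\ell_i/2]$. The upper bound in Proposition 10 gives, in the rescaled units,
$$\operatorname{vol}(\mathcal B\cap B(x_i,t))\lesssim\Lambda t^7m^2.$$
Apply Proposition 7(4) to the chart $(x_i,t,I)$ and let $i\to\infty$. This gives
$$\mathsf A_\infty(\mathbb B_{t/40}(a))\lesssim\Lambda t^7.$$
By Lemma 9, $\dim Z_\infty\le2$, a contradiction. Hence $\dim Z\le2$.

**The $G_2$ case.** If $X$ is a $G_2$ limit, then $X\times\mathbb R$ is a $\mathrm{Spin}(7)$ limit. Its set of points that are not good is translation invariant, so it has the form $Z\times\mathbb R$. Since $\dim(Z\times\mathbb R)\ge\dim Z+1$, we get $\dim Z\le1$.

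At a good point, the parallel field along $\mathbb R$ lifts to the local cover and extends across the axis. It splits the cover $\Gamma$-equivariantly. Contracting the Cayley form with this field gives the required torsion-free $G_2$-structure on the other factor. ∎
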